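\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\np}{\mathbf n}
\newcommand{\hin}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title{Conical quasi-harmonic spheres in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m\ge3$ and $n\ge2$. We construct infinitely many quasi-harmonic spheres $\R^m\to\Sph^n$ whose gradient decays like $|x|^{-1}$. Thus the harmonic map heat flow into a round sphere has isolated self-similar singularities even in the dimensions $m\ge7$, where corotational ones do not exist.
\end{abstract}

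\maketitle

\section{Introduction}

In the terminology of Lin and Wang \cite{LW}, a \emph{quasi-harmonic sphere} in $\Sph^n$ is a nonconstant smooth solution $v:\R^m\to\Sph^n$ of
\begin{equation}\label{eq:qhs}
 \Delta v-\frac12x\cdot dv+|dv|^2v=0,\qquad \int_{\R^m}|dv|^2e^{-|x|^2/4}<\infty .
\end{equation}
We call it \emph{conical} if
\begin{equation}\label{eq:conical}
 |dv(x)|\le \frac{C}{1+|x|}.
\end{equation}
Quasi-harmonic spheres are the profiles of self-similar singularities of the harmonic map heat flow, and \eqref{eq:conical} says that the singularity is isolated. It excludes the maps obtained from lower dimensions by adding dummy variables.

Fan \cite{Fan} found infinitely many corotational examples $\R^m\to\Sph^m$ for $3\le m\le6$; see \cite{AKS} and its references for their stability. Bizo\'n and Wasserman \cite{BW} proved that there are no corotational examples for $m\ge7$. In those dimensions corotational blow-up is of type II, and it was constructed in \cite{BS,GIN}. The existence results in high dimensions adapt the target to the domain. Gastel \cite{Gas} uses an eigenmap $\Sph^{m-1}\to\Sph^{n-1}$ whose degree is large in terms of $m$, and Glogi\'c, Kistner and Sch\"orkhuber \cite{GKS} design a non-round rotationally symmetric target for each $m\ge4$. For $n=2$ there are no such eigenmaps, and the singularities of flows into $\Sph^2$ constructed by D\'avila, del Pino, Pesce and Wei \cite{DPPW} are of type II. In the direction of nonexistence, Li and Sun \cite{LS} recently excluded quasi-harmonic spheres in closed targets with a convex supporting covering. Their main step is that, in a target without harmonic spheres, a quasi-harmonic sphere of least dimension is conical.

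We ask whether the theorem of Bizo\'n and Wasserman reflects a property of the equation or only of the ansatz. Does $\Sph^m$, or even a fixed sphere, carry a conical quasi-harmonic sphere defined on $\R^m$ for every large $m$? The following theorem answers this for all pairs of dimensions.

\begin{theorem}\label{thm:qhs}
For every $m\ge3$ and $n\ge2$ there are infinitely many conical quasi-harmonic spheres $\R^m\to\Sph^n$, no two of which differ by orthogonal transformations of the domain and the target.
\end{theorem}

In contrast with \cite{Fan,Gas,GKS}, the single target $\Sph^2$ serves for all $m$, and the maps do not come from an ordinary differential equation. They also give conical quasi-harmonic spheres in every manifold containing a totally geodesic round two-sphere.

\vspace{2ex}

A solution of \eqref{eq:qhs} corresponds to the self-similar solution $u(x,t)=v(x/\sqrt{-t})$ of
\begin{equation}\label{eq:flow}
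 \partial_tu=\Delta u+|du|^2u\qquad\text{on }\R^m\times(-\infty,0).
\end{equation}
Write $x=(x',x'')\in\mathbb C\times\R^{m-2}$ and $v=(v',v_3)\in\mathbb C\times\R=\R^3$. We say that $v$ is \emph{$k$-equivariant} if
\[
 v(e^{i\theta}x',Ax'')=\bigl(e^{ik\theta}v'(x),v_3(x)\bigr),\qquad \theta\in\R,\quad A\in SO(m-2).
\]
Put $G_r(x)=(4\pi r^2)^{-m/2}e^{-|x|^2/(4r^2)}$, $G=G_1$, and
\[
 \Gamma=\{|x'|^2=2,\ |x''|^2=2(m-3)\},\qquad \Lambda_m=8\pi\int_\Gamma G\,d\mathcal H^{m-2}.
\]
Theorem~\ref{thm:qhs} is a consequence of a more precise result for the flow.

\begin{theorem}\label{thm:flow}
Let $m\ge3$. For every integer $k\ge k_0(m)$ there is a smooth $k$-equivariant self-similar solution $u:\R^m\times(-\infty,0)\to\Sph^2$ of \eqref{eq:flow} with
\[
 0<\frac{-t}2\int_{\R^m}|du(x,t)|^2G_{\sqrt{-t}}(x)\,dx<\Lambda_m .
\]
It extends smoothly to $(\R^m\times(-\infty,0])\setminus\{(0,0)\}$, and $u(x,0)=v_\infty(x/|x|)$ for a nonconstant smooth map $v_\infty:\Sph^{m-1}\to\Sph^2$.
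\end{theorem}

The profile comes from a three-parameter min-max argument for the Ginzburg--Landau approximation of Chen and Struwe \cite{CS}. The competitors carry a bubble and an antibubble near $\Gamma$, and their attraction keeps the energy below $\Lambda_m$, the cost of two bubbles. This use of an attracting pair goes back to Taubes \cite{Tau}. The twisting number $k$ excludes both a single bubble and singularities on $\{x'=0\}$.

That the singularity is isolated is proved by the method of Li and Sun \cite[Lemma~3.1, Steps~2 and~3]{LS}. Near a point $(\xi,0)$ with $\xi\ne0$, a self-similar flow becomes invariant in the direction $\xi$. A positive terminal density would therefore produce a nontrivial object of lower dimension. In \cite{LS} this is ruled out by minimality of the dimension and the absence of harmonic spheres. Neither is available here. Instead, the object inherits a symmetry, and we show that it must then be trivial at the energies in question.

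Both restrictions in Theorem~\ref{thm:qhs} are necessary. For $n=1$ there are no quasi-harmonic spheres by \cite[Theorem~1.1]{LS}, and for $m=2$ there are none by \cite[Proposition~2.2]{LS}. Some twisting is necessary too: for $k=0$, the choice $Y=x-x_*$ in \eqref{eq:reduced-stress} below shows that a solution satisfying \eqref{eq:conical} is constant.

\section{Local estimates}

Let $\np=(0,0,1)$ and $\mathcal L=\Delta-\frac12x\cdot\nabla$. For $\varepsilon>0$ and $v:\R^m\to\R^3$ with $|v|\le1$, set
\[
 \psi=1-|v|^2,\quad \lambda=\frac{\psi}{\varepsilon^2},\quad F=\frac{\psi^2}{4\varepsilon^2},\quad e=\frac12|dv|^2+F,\quad E(v)=\int_{\R^m}eG .
\]
We study the equation
\begin{equation}\label{eq:GL}
 \mathcal Lv+\lambda v=0 .
\end{equation}
The value $\varepsilon=0$ stands for $|v|=1$, $\lambda=|dv|^2$ and $F=0$. A smooth $k$-equivariant solution of \eqref{eq:GL} is \emph{admissible} if $|v|\le1$, $E(v)\le\Lambda_m$, and $|dv|/(1+|x|)$ is bounded. In this section constants depend only on $m$ unless otherwise indicated. In particular, they do not depend on $k$ or $\varepsilon$.

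Let $\rho=|x'|$. For $m\ge4$ let $\sigma=|x''|$ and $\Omega=\{(\rho,\sigma):\rho>0,\sigma>0\}$. For $m=3$ let $\sigma=x_3$ and $\Omega=\{(\rho,\sigma):\rho>0\}$. We regard $\Omega$ as a subset of the $(x_1,x_3)$-plane, write $D_r$ for discs in that plane and $B_r$ for balls in $\R^m$, and write $\nabla v=(v_\rho,v_\sigma)$. For a $k$-equivariant map,
\[
 |dv|^2=|\nabla v|^2+q,\qquad q=\frac{k^2|v'|^2}{\rho^2},\qquad E(v)=\int_\Omega eW\,d\rho\,d\sigma,
\]
where $W=c_m\rho\,\sigma^{m-3}e^{-(\rho^2+\sigma^2)/4}$. The only critical point of $W$ in $\Omega$ is the point $x_*=(\sqrt2,\sqrt{2(m-3)})$ representing $\Gamma$. Put $W_*=W(x_*)$. Then $\Lambda_m=8\pi W_*$, and $\nabla^2\log W\le-\frac12$ gives
\begin{equation}\label{eq:W}
 W(x)\le W_*e^{-|x-x_*|^2/4}.
\end{equation}

Multiplying \eqref{eq:GL} by $dv(X)$ gives the stress identity
\begin{equation}\label{eq:stress}
 \int_{\R^m}\Bigl(e\Div X-\hin{\partial_iv}{\partial_jv}\partial_iX^j\Bigr)=\frac12\int_{\R^m}\hin{x\cdot dv}{dv(X)} .
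\end{equation}
On $\Omega$ the equation reads $W^{-1}\Div(W\nabla v)-k^2\rho^{-2}(v',0)+\lambda v=0$, and multiplication by $WY\cdot\nabla v$ gives
\begin{equation}\label{eq:reduced-stress}
 \int_\Omega\Bigl(e\Div(WY)-W\hin{\partial_av}{\partial_bv}\partial_aY^b-Wq\frac{Y^\rho}\rho\Bigr)=0 .
\end{equation}
This holds for $Y\in C_0^1(\overline\Omega,\R^2)$, because $W$ vanishes on $\partial\Omega$.

We start with Struwe's monotonicity formula \cite{Str}, written along the paths of centers used in \cite[Section~7]{CM}; compare \cite[Proposition~2.3]{LS}. Let
\[
 \Phi(a,r)=r^2\int_{\R^m}e(x)G_r(x-a)\,dx .
\]

\begin{prop}\label{prop:mono}
Let $v$ be admissible, $a\in\R^m$ and $T\in\R$. If $T\le0$ or $\varepsilon=0$, then $\Phi(sa,\sqrt{1+s^2T})$ is nonincreasing in $s\ge0$ as long as $1+s^2T>0$. Consequently
\begin{equation}\label{eq:morrey}
 r^{2-m}\int_{B_r(a)}e\le C\Phi(a,r)\le C\Lambda_m
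\end{equation}
for $0<r\le1$, and for all $r>0$ if $\varepsilon=0$.
\end{prop}

\begin{proof}
Put $h=1+s^2T$, $\widetilde G=G_{\sqrt h}(x-sa)$ and $Z=a+sTx$. Then
\[
 \partial_s(h\widetilde G)=2sT\widetilde G-\Div(Z\widetilde G),\qquad x-\frac{x-sa}h=\frac shZ .
\]
The growth bound on $dv$ allows $X=Z\widetilde G$ in \eqref{eq:stress}, and we obtain
\[
 \frac{d}{ds}\Phi(sa,\sqrt h)=2sT\int F\widetilde G-\frac s{2h}\int|dv(Z)|^2\widetilde G .
\]
For \eqref{eq:morrey}, take $T=r^2-1$ and compare $s=1$ with $s=0$.
\end{proof}

A rescaling $V(y)=v(a+ry)$ has density $r^2e$ and solves
\begin{equation}\label{eq:rescaled}
 \Delta V+b\cdot dV+\lambda V=0,\qquad b=-\tfrac12r(a+ry),
\end{equation}
with $\delta=\varepsilon/r$ in place of $\varepsilon$. The value $\delta=\infty$ stands for $\lambda=F=0$.

\begin{lem}\label{lem:compact}
Let $V$ solve \eqref{eq:rescaled} on $B_1$ with $|V|\le1$, $|b|\le b_0$ and $e\le K$. Then
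\begin{equation}\label{eq:lambda}
 (1-|y|^2)^2\lambda\le C(b_0)(K+\sqrt K).
\end{equation}
A sequence of such solutions with $b_j\to b$ and $\delta_j\to\delta\in[0,\infty]$ subconverges in $C^1_{\rm loc}$ to a solution with parameter $\delta$, and the densities converge locally uniformly.
\end{lem}

\begin{proof}
For \eqref{eq:lambda} we may assume $0<\delta<\infty$. Let $\zeta=1-|y|^2$ and consider a positive maximum of $\zeta^2\lambda$. If $|V|^2\le\frac12$ there, then $\lambda\le8F\le8K$. Otherwise
\[
 \delta^2(\Delta+b\cdot\nabla)\lambda=2\lambda|V|^2-2|dV|^2\ge\lambda-4K,
\]
while maximality gives $\zeta^2(\Delta+b\cdot\nabla)\lambda\le C\lambda$. Thus $\zeta^2\lambda\le4K+C\psi\le4K+4CK/\lambda$, which proves \eqref{eq:lambda}. Compactness follows from $W^{2,p}$ estimates. If $\delta=0$, then $F_j=\delta_j^2\lambda_j^2/4\to0$ and $|V|=1$, which forces the weak limit of $\lambda_j$ to be $|dV|^2$.
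\end{proof}

We shall use the following point selection. Suppose that rescalings of admissible solutions, by factors $r_j\le1$, have bounded drift on $B_1$ and $\sup_{B_{1/4}}e_j\to\infty$. Let $y_j$ maximize $(\frac12-|y|)^2e_j$ on $\overline B_{1/2}$, and rescale about $y_j$ by $s_j=e_j(y_j)^{-1/2}$. A subsequence converges to an entire solution $U$ of \eqref{eq:rescaled} with $b=0$, some $\delta\in[0,\infty]$, and
\begin{equation}\label{eq:blowup}
 |U|\le1,\qquad e_U\le e_U(0)=1,\qquad \int_{B_R}e_U\le CR^{m-2}.
\end{equation}
We call $U$ a \emph{blow-up limit}. Define
\[
 \ell_1(x)=\min\{\rho,(1+|x|)^{-1}\},\qquad \ell(x)=\tfrac14\min\{\ell_1(x),\sigma\},
\]
where $\sigma$ is omitted if $m=3$. The next lemma collects three standard planar facts.

\begin{lem}\label{lem:planar}
\textup{(i)} There is $\eta_0>0$ such that, if $v$ is admissible with $\varepsilon>0$, $x\in\Omega$, $s\le\ell(x)$ and $\int_{D_s(x)}e\le\eta_0$, then $s^2e(x)\le C$.

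\textup{(ii)} If $f\in H^1(D_1,\Sph^2)$ satisfies $|\Delta f+|\nabla f|^2f|\le K(1+|\nabla f|)$ off a finite set, then $\nabla f\in L^p_{\rm loc}(D_1)$ for all $p<\infty$.

\textup{(iii)} Suppose that a blow-up limit $U$ depends on two variables only and $\int_{\R^2}e_U<\infty$. Then $\delta=0$, $U$ is a rational function or the conjugate of one, and $\int_{\R^2}e_U=4\pi|\deg U|\ge4\pi$.
\end{lem}

\begin{proof}
(i) The Bochner formula gives $\mathcal Le\ge\lambda^2|v|^2-2\lambda|dv|^2\ge-8e^2$. Here we complete the square if $|v|^2\ge\frac12$ and use $\lambda\le8F$ otherwise. On invariant functions, $\mathcal L$ is the planar operator $\Delta+\nabla\log W\cdot\nabla$, and $|\nabla\log W|\le C/s$ on $D_s(x)$. Point selection and the planar mean value inequality give the assertion, as in \cite{Sch}.

(ii) Points have zero capacity, so $-\Delta f=A\cdot\nabla f+g$ weakly on $D_1$, where $A^{ij}=f^i\nabla f^j-f^j\nabla f^i$ and $g\in L^2$. By \cite[Theorem~1.1]{ST}, an $H^1$ solution of such a system with antisymmetric $A\in L^2$ and $g\in L^p$, $1<p<2$, belongs to $W^{2,p}_{\rm loc}$.

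(iii) If $0<\delta<\infty$, the Pohozaev identity gives $\int F=0$, so $\lambda=0$. Thus for $\delta>0$ the components of $U$ are bounded harmonic functions, contrary to $e_U(0)=1$. For $\delta=0$, $U$ extends to a harmonic map $\Sph^2\to\Sph^2$ by \cite{SU}, and such a map is holomorphic or antiholomorphic.
\end{proof}

Bubbles of a weighted energy sit at critical points of the weight; see Li and Wang \cite{LiW}. We need a version of this principle that is uniform in $k$ and near $\partial\Omega$.

\begin{prop}\label{prop:interior}
For $d>0$, every admissible solution with $\varepsilon>0$ satisfies $\ell^2e\le C(d)$ on $\Omega\setminus D_d(x_*)$.
\end{prop}

\begin{proof}
Suppose that $\ell_j^2e_j(x_j)\to\infty$, where $\ell_j=\ell(x_j)$, and rescale about $x_j$ by $\ell_j$. The drifts are bounded. We have $\delta_j\to0$, since otherwise interior gradient estimates would bound the densities. By \eqref{eq:morrey} and the symmetry, the rescaled densities are bounded in $L^1(D_1)$, so they subconverge to a measure $\nu$ on $D_1$. By Lemma~\ref{lem:planar}(i), they are locally bounded off a finite set, and $\nu(\{0\})>0$.

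We claim that
\begin{equation}\label{eq:nu}
 \nu(\overline D_s\setminus\{0\})=o(s)\qquad(s\to0).
\end{equation}
Off the finite set, Lemma~\ref{lem:compact} applies on small $m$-dimensional balls. Let $\kappa_j=k_j\ell_j/\rho(x_j)$. If $\kappa_j\to\infty$, then $q\le2e$ forces the limit map to take values in $\{\pm\np\}$, so its density vanishes. If $\kappa_j$ is bounded, so is the rescaled $q_j$, and the limit satisfies the hypothesis of Lemma~\ref{lem:planar}(ii). In both cases \eqref{eq:nu} follows.

The weights $W(x_j+\ell_jy)/W(x_j)$ subconverge smoothly to a positive function $\omega$. Since
\[
 \nabla\log W=\Bigl(\frac1\rho-\frac\rho2,\ \frac{m-3}\sigma-\frac\sigma2\Bigr),
\]
we have $\ell|\nabla\log W|\ge c(d)$ outside $D_d(x_*)$. Hence $\nabla\omega(0)\ne0$. Let $\chi_s$ be a cutoff on $D_s$, equal to $1$ on $D_{s/2}$, with $|\nabla\chi_s|\le C/s$. Take $Y=\chi_sy$ in the rescaled form of \eqref{eq:reduced-stress}. As $2e-|\nabla v|^2\ge q$,
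\[
 \limsup_{j\to\infty}\int\chi_sq_j\le C\nu(\overline D_s\setminus\{0\})+Cs .
\]
Now take $Y=\chi_s\nabla\omega(0)$. Using the last inequality, we get
\[
 |\nabla\omega(0)|^2\nu(\{0\})\le Cs^{-1}\nu(\overline D_s\setminus\{0\})+Cs .
\]
This contradicts \eqref{eq:nu}.
\end{proof}

\begin{prop}\label{prop:global}
There is $k_0(m)$ such that every admissible solution with $k\ge k_0$ and $\varepsilon>0$ satisfies
\[
 e(x)\le C(d)(1+|x|)^2\qquad\text{whenever }\dist(x,\Gamma)\ge d .
\]
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:l1}
 \ell_1^2e\le C(d)\qquad\text{whenever }\dist(x,\Gamma)\ge d .
\end{equation}
For $m=3$ this is Proposition~\ref{prop:interior}. Let $\alpha=m-3\ge1$ and suppose that \eqref{eq:l1} fails along a sequence. Then $\sigma/\ell_1\to0$ along it, and point selection gives a blow-up limit $U$ at scales $s_j=o(\ell_1)$. By Proposition~\ref{prop:interior} the selected points satisfy $\sigma\le Cs_j$. After a translation, $U$ is therefore $SO(m-2)$-invariant. The identity
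\[
 x_1\partial_2v-x_2\partial_1v=k\,\np\times v
\]
gives $\partial_2U=\kappa\,\np\times U$, where $\kappa=\lim k_js_j/\rho_j$. If this limit is infinite, then $U'=0$ and we take $\kappa=0$.

So $U$ reduces to the half-plane $(y_1,\sigma)=(r\cos\phi,r\sin\phi)$, with density $e=\frac12|\nabla U|^2+P$, where $P=\frac12\kappa^2|U'|^2+F$. It satisfies \eqref{eq:reduced-stress} with weight $\sigma^\alpha$ and without the last term. Let $J(R)=R^{-\alpha}\int_{r<R}e\sigma^\alpha$. Radial fields give
\[
 J'(R)=R^{-\alpha}\int_{r=R}|U_r|^2\sigma^\alpha+2R^{-\alpha-1}\int_{r<R}P\sigma^\alpha .
\]
By \eqref{eq:blowup}, $J$ increases to a finite limit $J_\infty>0$. Hence
\[
 \int_{R/2<r<4R}(|U_r|^2+P)\sigma^\alpha=o(R^\alpha).
\]
Take $Y=\zeta(r)\cos\phi\,\partial_\phi$, where $\zeta$ is a cutoff on $(R/2,4R)$ equal to $1$ on $[R,2R]$. This yields
\[
 \int\zeta e\Bigl(\frac{\alpha\cos^2\phi}{\sin\phi}+\sin\phi\Bigr)\sigma^\alpha
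 =\int\Bigl(\zeta\sin\phi\,(|U_r|^2+2P)+\zeta'\cos\phi\,\hin{U_r}{U_\phi}\Bigr)\sigma^\alpha .
\]
The right side is $o(R^\alpha)$. The bracket on the left is at least $1$, so the left side is at least $((2^\alpha-1)J_\infty+o(1))R^\alpha$. This contradiction proves \eqref{eq:l1}.

Next let $a=(0,a'')$ and rescale $v$ about $a$ by $(1+|a|)^{-1}$, obtaining $V$. It remains to bound the density of $V$ on $B_{1/4}$. On $B_1$ we have $|b|\le1$, and \eqref{eq:l1} and \eqref{eq:lambda} give $e+\lambda\le C_0\rho^{-2}$. Thus $f=|V'|^2$ satisfies
\[
 (\Delta+b\cdot\nabla)f=2|dV'|^2-2\lambda f\ge2(k^2-C_0)\rho^{-2}f .
\]
Let $\zeta=1-|y|^2$ and $g=\rho^2/\zeta^2$, so that $(\Delta+b\cdot\nabla)g\le C_1(\rho^{-2}+\zeta^{-2})g$. For $k\ge2$, smoothness and equivariance give $V'=O(\rho^2)$, so $f/g$ vanishes on $\{\rho=0\}\cup\partial B_1$. At a positive maximum of $f/g$,
\[
 2(k^2-C_0)\rho^{-2}\le C_1(\rho^{-2}+\zeta^{-2}).
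\]
If $k^2\ge C_0+C_1$, then $\zeta\le\rho$ at that point, and the maximum is at most $1$. Hence $|V'|\le2\rho$ on $B_{1/2}$.

Suppose that the densities on $B_{1/4}$ are unbounded along a sequence, and take a blow-up limit $U$. The selected points satisfy $\rho\le Cs_j$, so $U'=0$. If $\delta=0$ or $\delta=\infty$, then $e_U=0$ at once. Otherwise $U_3$ is a bounded entire solution of the Allen--Cahn equation. Modica's inequality $\frac12|dU|^2\le F$ \cite{Mod} and the stress identity imply that $R^{1-m}\int_{B_R}e_U$ is nondecreasing. By \eqref{eq:blowup}, again $e_U=0$. This contradicts $e_U(0)=1$.
\end{proof}

Below the level $\Lambda_m$, one bubble could still form on $\Gamma$. We show that it cannot carry all of the energy.

\begin{prop}\label{prop:limit}
After increasing $k_0(m)$, the following holds. Fix $k\ge k_0$ and $0<\Lambda_0\le\Lambda<\Lambda_m$. Let $v_j$ be admissible, with $0<\varepsilon_j\to0$ and $\Lambda_0\le E(v_j)\le\Lambda$. Then a subsequence converges in $C^1_{\rm loc}(\R^m\setminus\Gamma)$ to a nonconstant admissible solution $v$ with $\varepsilon=0$ and $E(v)\le\Lambda$.
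\end{prop}

\begin{proof}
Proposition~\ref{prop:global} and Lemma~\ref{lem:compact} give the convergence. By Lemma~\ref{lem:planar}(ii) and elliptic regularity, the limit is smooth across $\Gamma$. It is admissible and $E(v)\le\Lambda$.

Assume that $v$ is constant, hence equal to $\pm\np$. In this proof $D_r=D_r(x_*)$, and $o(1)$ refers to $j\to\infty$ with $k$ fixed. By dominated convergence all the energy concentrates at $x_*$, so
\begin{equation}\label{eq:below-two}
 \limsup_{j\to\infty}\int_{D_1}e_j\le\Lambda/W_*<8\pi .
\end{equation}

\vspace{1ex}
\noindent\textbf{Step 1. Pointwise bounds.}
Let $p_j$ maximize $e_j$ on $\overline D_1$. Put $s_j=e_j(p_j)^{-1/2}$ and $d_j=|(\rho,\sigma)-p_j|$. Then $p_j\to x_*$ and $s_j\to0$. Since $k$ is fixed, the blow-up limit at $p_j$ depends on two variables. By Lemma~\ref{lem:planar}(iii) and \eqref{eq:below-two}, $\varepsilon_j=o(s_j)$ and the limit has degree $\pm1$. Its density is $16(4+|y|^2)^{-2}\le|y|^{-2}$. Also $\psi_j\le2\varepsilon_j/s_j=o(1)$ on $D_1$.

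We claim that $d_j^2e_j\le2$ on $D_1$ for large $j$. If this fails at points $x_j$, then $r_j=d_j(x_j)$ satisfies $r_j\to0$ and $r_j/s_j\to\infty$. Rescale about $p_j$ by $r_j$. Energy at least $4\pi$ concentrates at the origin. If the densities are unbounded on some annulus, a blow-up limit there carries a further $4\pi$. If they are not, the maps converge off the origin to a nonconstant harmonic map of finite energy, which again carries $4\pi$. Both alternatives contradict \eqref{eq:below-two}. The claim and \eqref{eq:lambda} give
\begin{equation}\label{eq:near}
 d_j^2(e_j+\lambda_j)\le C\qquad\text{on }D_{1/2}.
\end{equation}
We also have, uniformly,
\begin{equation}\label{eq:far}
 \lambda_j\le o(1)(1+|x|)^2\qquad\text{off }D_{1/2}.
\end{equation}
On bounded sets this follows from \eqref{eq:lambda}. Suppose $|x_j|\to\infty$ and let $r_j=(1+|x_j|)^{-1}$. For fixed large $R$, Proposition~\ref{prop:mono} with $a=x_j$, $T=r_j^2-1$ and $s=R/|x_j|$ gives
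\[
 \Phi_j(x_j,r_j)\le\Phi_j\bigl(Rx_j/|x_j|,1-o(1)\bigr)\le Ce^{-(R-|x_*|)^2/4}+o(1).
\]
So $\Phi_j(x_j,r_j)\to0$. The rescalings about $x_j$ by $r_j$ have bounded drift and density, and their densities tend to zero by Lemma~\ref{lem:compact}. Now \eqref{eq:lambda} proves \eqref{eq:far}.

\vspace{1ex}
\noindent\textbf{Step 2. A second moment estimate.}
We omit the index $j$ on maps and densities. Let $\chi$ be a cutoff on $D_{1/2}$ equal to $1$ on $D_{1/4}$, and put
\[
 I=\int_{D_{1/8}}|v'|^2,\qquad M=\int_\Omega\chi^2d_j^2e .
\]
Then $I=o(1)$. The bubble gives $\liminf I/s_j^2>0$, so $\varepsilon_j^2=o(I)$. We claim that $M\le CI$.

Let $\zeta=\min\{d_j,1\}$ and test $\mathcal Lv'=-\lambda v'$ with $\zeta^2v'G$. Use \eqref{eq:near}, \eqref{eq:far} and the Gaussian Hardy inequality
\[
 \int|x|^2|f|^2G\le16\int|df|^2G+4m\int|f|^2G
\]
for $f=\zeta v'$. The result is
\[
 \int_{\R^m}\zeta^2\bigl(|dv'|^2+|x|^2|v'|^2\bigr)G\le C\int_{\R^m}|v'|^2G .
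\]
The bracket is at least $(k^2\rho^{-2}+\rho^2)|v'|^2\ge2k|v'|^2$. For large $k_0$ we can thus absorb the part of the right side lying off $D_{1/8}$, and
\begin{equation}\label{eq:cacc}
 \int_{\R^m}\bigl(\zeta^2|dv'|^2+|v'|^2\bigr)G\le CI .
\end{equation}
On $D_1$ we have $\psi\mathcal L\psi=8F|v|^2-2\psi|dv|^2\ge4F-4\psi e$. Multiplying by $\chi^2d_j^2W$ and integrating gives
\begin{equation}\label{eq:psi}
 \int_\Omega\chi^2d_j^2(|\nabla\psi|^2+F)\le o(1)M+C\int_{D_1}\psi^2\le o(1)M+C\varepsilon_j^2 .
\end{equation}
At points of $D_{1/2}$ where $|v'|\le\frac12$, we have $|v_3|\ge\frac12$ and hence $e\le C(|dv'|^2+|\nabla\psi|^2+F)$. At the other points $d_j^2e\le C|v'|^2$ by \eqref{eq:near}. The claim follows from \eqref{eq:cacc} and \eqref{eq:psi}.

\vspace{1ex}
\noindent\textbf{Step 3. Balancing.}
Let $\chi_1$ be a cutoff on $D_{1/4}$ equal to $1$ on $D_{1/8}$. In \eqref{eq:reduced-stress} take $Y$ to be $\chi_1$ times a constant vector. Since $\int\chi_1e\ge1$ and $\nabla W=\nabla W(p_j)+O(d_j)$, we get
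\[
 |\nabla W(p_j)|\le C(M^{1/2}+k^2I).
\]
Next take $Y=\chi_1(x-p_j)$. On $D_{1/8}$ the integrand is
\[
 W\Bigl(\frac{\rho(p_j)}\rho\,q+2F\Bigr)+e\,(x-p_j)\cdot\nabla W,
\]
and the remaining region contributes $O(M)$. Therefore
\[
 k^2I\le CM+C|\nabla W(p_j)|M^{1/2}\le CM+Ck^2IM^{1/2}\le(C+o(1))I .
\]
Since $I>0$, this is impossible when $k_0$ is large.
\end{proof}

\section{A conical quasi-harmonic sphere}

Ginzburg--Landau maps can lose degree at scale $\varepsilon$. We therefore use an invariant that records the position and size of a bubble within a window of larger scales. Expressing degree through an extension by averages is an idea of Bourgain, Brezis and Mironescu \cite{BBM}; see \cite{VS} for the role of hyperbolic geometry and \cite{BC} for the decomposition into bubbles.

Let $\mathbb H=\R^2\times(0,\infty)$. Distances and balls in $\mathbb H$ are hyperbolic, while derivatives and integrals are Euclidean. Fix a mollifier $\varphi$ supported in the unit disc. For an $\R^3$-valued planar map $f$ put
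\[
 \hat f(y,t)=\int f(y+tz)\varphi(z)\,dz .
\]
Then $t|d\hat f|\le C\|\nabla f\|_2$, and $|d\hat f|\le C\mathcal M(y)$, where $\mathcal M$ is the maximal function of $|\nabla f|$. Hence
\begin{equation}\label{eq:cubic}
 \int_{\{t|d\hat f|\le\eta\}}|d\hat f|^3\le\int_{\R^2}\int_0^\infty\min\{C\mathcal M,\eta/t\}^3\,dt\,dy\le C\eta\|\nabla f\|_2^2 .
\end{equation}
In particular $\|d\hat f\|_3\le C\|\nabla f\|_2$. With the appropriate orientation, every finite-energy map $f:\R^2\to\Sph^2$ satisfies
\begin{equation}\label{eq:degree}
 \frac3{4\pi}\int_{\mathbb H}\det d\hat f=\deg f\in\mathbb Z,\qquad 4\pi|\deg f|\le\frac12\int|\nabla f|^2 .
\end{equation}
Indeed, for smooth maps that are constant near infinity the first identity is Stokes' theorem, and such maps are dense by \cite[Section~4]{ScU}.

Let $S\subset\R^4$ be the unit sphere centered at $\xi_0=(1,0,0,0)$, so that $0\in S$. Fix a smooth map $\gamma:\R^3\to S$ of degree one that vanishes outside the unit ball. Let $\mathbb B_L\subset\mathbb H$ be the ball of radius $L$ about $Q_L=(x_*,e^{-2L})$. On it, $|y-x_*|\le e^{-L}$ and $e^{-3L}\le t\le e^{-L}$. Define
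\[
 g_L=\gamma\bigl(L^{-1}\exp_{Q_L}^{-1}\bigr),\qquad \Psi_L(f)=\frac3{4\pi}\int_{\mathbb H}g_L\det d\hat f\in\R^4 .
\]
The function $g_L$ vanishes outside $\mathbb B_L$ and is $C/L$-Lipschitz. The functional $\Psi_L$ depends only on the restriction of $f$ to $D_{2e^{-L}}(x_*)$ and is continuous under uniform convergence.

\begin{lem}\label{lem:window}
Let $D$ be a disc centered at $x_*$ and let $A<8\pi$. If $L$ is sufficiently large, $0<\varepsilon\le e^{-4L}$, $|f|\le1$ and
\[
 \int_D\Bigl(\frac12|\nabla f|^2+\frac{(1-|f|^2)^2}{4\varepsilon^2}\Bigr)\le A,
\]
then $\dist(\Psi_L(f),S\cup(-S))<\frac12$. If $A<4\pi$, then $|\Psi_L(f)|<\frac12$.
\end{lem}

\begin{proof}
Consider a sequence of counterexamples $f_j$ with $L_j\to\infty$. Fix a small $\eta>0$ and let $Z_j=\mathbb B_{L_j}\cap\{t|d\hat f_j|\ge\eta\}$. For any $(y_j,t_j)\in Z_j$, the maps $f_j(y_j+t_j\,\cdot)$ subconverge weakly in $H^1_{\rm loc}(\R^2)$, and their extensions converge in $C^1_{\rm loc}(\mathbb H)$. The limit has energy at least $c\eta^2$. It is $\Sph^2$-valued because $\varepsilon_j/t_j\to0$.

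Suppose that sequences $P_j^i=(y^i_j,t^i_j)\in Z_j$, $1\le i\le N$, have mutual distances tending to infinity, and let $f^i$ be the corresponding limits. Pass to a subsequence along which all relative scales and positions converge, possibly to infinity. Let $K_i\subset\R^2$ be a compact set that avoids the limits of $(y_j^l-y_j^i)/t_j^i$ for those $l$ with $t_j^l/t_j^i\to0$. The sets $y_j^i+t_j^iK_i$ are disjoint for large $j$. Lower semicontinuity and exhaustion give
\begin{equation}\label{eq:sum}
 \sum_{i=1}^N\frac12\int|\nabla f^i|^2\le A .
\end{equation}
Thus $N\le CA\eta^{-2}$. Selecting sequences successively, we arrive at a subsequence and a family, possibly empty, such that $Z_j$ stays within bounded distance of $\{P_j^1,\dots,P_j^N\}$.

Let $R$ be large. By \eqref{eq:cubic}, the complement of the balls of radius $R$ about the $P_j^i$ contributes at most $C\eta A$ to $\Psi_{L_j}(f_j)$. On each ball, $g_{L_j}$ is constant up to $CR/L_j$. Letting $j\to\infty$ and then $R\to\infty$, we get from \eqref{eq:degree}
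\[
 \limsup_{j\to\infty}\Bigl|\Psi_{L_j}(f_j)-\sum_i\deg(f^i)\,g_{L_j}(P_j^i)\Bigr|\le C\eta A<\frac14
\]
for suitable $\eta$. By \eqref{eq:degree} and \eqref{eq:sum}, $\sum_i|\deg f^i|\le1$, and this sum is zero if $A<4\pi$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:main}
If $k_0(m)$ is large enough, then for each $k\ge k_0$ there is a $k$-equivariant conical quasi-harmonic sphere $v:\R^m\to\Sph^2$ with $E(v)<\Lambda_m$.
\end{lem}

\begin{proof}
\noindent\textbf{Step 1. A family below the energy of two bubbles.}

The set $\mathcal K=\{W\ge W_*/10\}\subset\Omega$ is compact and convex. Fix $r_0>0$ so small that the $3r_0$-neighborhood of $\mathcal K$ is relatively compact in $\Omega$ and $W\le W_*/8$ within distance $3r_0$ of $\partial\mathcal K$. In particular $D_{3r_0}(x_*)\subset\mathcal K$. Let $\chi_0(r)$ be a cutoff equal to $1$ for $r\le r_0/2$ and to $0$ for $r\ge r_0$. For small $\mu>0$ define
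\[
 \omega(re^{i\phi})=(e^{i\phi}\sin\vartheta,\cos\vartheta),\qquad \vartheta=2\arctan\frac{\mu\chi_0(r)}r .
\]
This map has degree $\pm1$ and equals $\np$ outside $D_{r_0}$. Moreover
\[
 \frac12|\nabla\omega|^2\le\beta+C\mu^2,\qquad \beta(y)=\frac{4\mu^2}{(\mu^2+|y|^2)^2},\qquad \int|\omega'|^2\le C\mu^2|\log\mu|,
\]
and $\int_{\R^2}\beta=4\pi$.

Let $\mathcal P=\mathcal K\times[0,3]$. For $s\in[0,3]$ define
\[
 (h,t,a)=\begin{cases}
 ((3s-1)r_0,\ 1,\ 1),&0\le s\le1,\\
 (2r_0,\ \varepsilon^{2(s-1)},\ 1),&1\le s\le2,\\
 (2r_0,\ \varepsilon^2,\ 3-s),&2\le s\le3 .
 \end{cases}
\]
For $p=(z,s)\in\mathcal P$, let $v_p$ be the $k$-equivariant Lipschitz map given on $\Omega$ by
\[
 v_p(\rho,\sigma)=(1-a)\np+a\,\omega\Bigl(\frac{\rho-z_1}t,\frac{|\sigma-z_2|-h}t\Bigr).
\]
As $s$ increases, a bubble and its mirror image are created, then shrunk, then erased. We have $|v_p|\le1$, and $v_p\equiv\np$ for $s=0$ and $s=3$.

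By \eqref{eq:W}, $W(\rho,z_2+l)+W(\rho,z_2-l)\le W_*(1+e^{-l^2/4})$, because one of the two points is at distance at least $l$ from $x_*$. The term $F$ vanishes for $s\le2$. For $s\ge2$ it is supported on a set of area $O(\varepsilon^4)$. Hence
\[
 E(v_p)\le W_*\int_{\{h+ty_2>0\}}\beta(y)\bigl(1+e^{-(h+ty_2)^2/4}\bigr)dy+Ck^2\mu^2|\log\mu|+C\varepsilon^2 .
\]
If $h\le\sqrt\mu$, then $t=1$ and the integral omits the half-plane $\{y_2<-\sqrt\mu\}$, on which $\beta$ has mass at least $c\mu$. If $h\ge\sqrt\mu$, then the bracket is at most $2-\mu/8$ on $\{y_2>0\}$. In both cases the integral is at most $8\pi-c\mu$. For $z\in\partial\mathcal K$, the first term on the right can be replaced by $8\pi\cdot W_*/8$.

Fix $\mu$ small in terms of $k$. We obtain $\Lambda<\Lambda_m$ such that, for all small $\varepsilon$,
\begin{equation}\label{eq:levels}
 \sup_{\mathcal P}E(v_p)\le\Lambda,\qquad \sup_{\partial\mathcal P}E(v_p)\le\Lambda_0:=2\pi W_* .
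\end{equation}

\vspace{2ex}
\noindent\textbf{Step 2. The min-max solution.}

Choose a disc $D$ about $x_*$ with $\Lambda<8\pi\inf_DW$ and $\Lambda_0<4\pi\inf_DW$. The point $\xi_0$ has distance $1$ from $S\cup(-S)$. Thus, for large $L$ and $\varepsilon\le e^{-4L}$, Lemma~\ref{lem:window} shows that every $k$-equivariant map with $|v|\le1$ satisfies
\begin{equation}\label{eq:avoid}
 E(v)\le\Lambda\ \Longrightarrow\ \Psi_L(v)\ne\xi_0,\qquad E(v)\le\Lambda_0\ \Longrightarrow\ |\Psi_L(v)|<\tfrac12 .
\end{equation}

We compute $\Psi_L(v_p)$. Let $z^\pm=z\pm(0,2r_0)$. We claim that, as $L\to\infty$,
\begin{equation}\label{eq:model}
 \Psi_L(v_p)=\deg(\omega)\bigl(g_L(z^+,t)-g_L(z^-,t)\bigr)+o(1),
\end{equation}
uniformly in $p$ and $\varepsilon\le e^{-4L}$. For $s\le1$, the gradient of $v_p$ is bounded independently of $L$ and $g_L(\cdot,1)=0$, so both sides tend to zero. For $1\le s\le2$, the two bubbles have supports at distance at least $2r_0$. At most one of them meets $D_{2e^{-L}}(x_*)$, so $\Psi_L(v_p)$ is the sum of the values of $\Psi_L$ on the two bubbles. The value on the first is
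\[
 \frac3{4\pi}\int_{\mathbb H}g_L(z^++ty,t\tau)\det d\hat\omega(y,\tau)\,dy\,d\tau=\deg(\omega)g_L(z^+,t)+o(1).
\]
Here we used that $\det d\hat\omega\in L^1$, that $(y,\tau)\mapsto(z^++ty,t\tau)$ is an isometry, and that $g_L$ is bounded and $C/L$-Lipschitz. The second bubble has the opposite degree. For $s\ge2$, the value at $s=2$ is multiplied by $a^3$, and $g_L(\cdot,\varepsilon^2)=0$. This proves \eqref{eq:model}.

The two main terms in \eqref{eq:model} have disjoint supports in the interior of $\mathcal P$. One covers $S$ with degree $\pm1$. The other takes values in $-S$, which does not enclose $\xi_0$. We may therefore fix $L$ so that $p\mapsto\Psi_L(v_p)$ represents a nonzero element of
\[
 \pi_3\bigl(\R^4\setminus\{\xi_0\},\{|\xi|<\tfrac12\}\bigr)\cong\mathbb Z .
\]

Now solve $\partial_\tau v=\mathcal Lv+\lambda v$ with initial value $v_p$. For fixed $\varepsilon$ this is a semilinear equation. The maximum principle gives $|v_p(\tau)|\le1$, so the solution is global. It is $k$-equivariant by uniqueness and depends continuously on $(p,\tau)$. Duhamel's formula for the Ornstein--Uhlenbeck semigroup bounds $dv_p(\tau)$ uniformly in $x$, $p$ and $\tau$, and does the same for higher spatial derivatives when $\tau\ge1$. Also
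\[
 \frac{d}{d\tau}E(v_p(\tau))=-\int|\partial_\tau v_p|^2G .
\]
Suppose that $E(v_p(\tau))\le\Lambda_0$ for all $p$ at some time $\tau$. By \eqref{eq:levels} and \eqref{eq:avoid}, the flow would then make the class above trivial. So the nested compact sets $\{p:E(v_p(\tau))\ge\Lambda_0\}$, $\tau\ge1$, are nonempty, and they have a common point. Along its trajectory choose $\tau_i\to\infty$ with $\int|\partial_\tau v|^2G\to0$. A subsequence converges to an admissible solution with energy in $[\Lambda_0,\Lambda]$.

This works for every small $\varepsilon$. Proposition~\ref{prop:limit} now gives a $k$-equivariant quasi-harmonic sphere $v$ with
\begin{equation}\label{eq:linear}
 E(v)\le\Lambda,\qquad |dv|\le C_v(1+|x|).
\end{equation}

\vspace{2ex}
\noindent\textbf{Step 3. The terminal densities are zero.}

By Proposition~\ref{prop:mono}, $\Phi(R\xi,1)$ is nonincreasing in $R$. Its limit is the Gaussian density of the self-similar flow at $(\xi,0)$. We claim that
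\begin{equation}\label{eq:terminal}
 \lim_{R\to\infty}\Phi(R\xi,1)=0\qquad(|\xi|=1).
\end{equation}
Suppose that this fails at $\xi$. By \eqref{eq:morrey} with $r=\sqrt2$, the complement of $B_K(R\xi)$ contributes at most $Ce^{-K^2/8}$ to $\Phi(R\xi,1)$. So there are $K$ and $c_0>0$ with
\begin{equation}\label{eq:lower}
 \int_{B_K(R\xi)}e\ge c_0\qquad\text{for all }R>0 .
\end{equation}

If the orbit of $\xi$ has dimension $m-2$, then \eqref{eq:lower} holds at every point of a cone of dimension $m-1$. Packing disjoint balls along this cone gives $\int_{B_R}e\ge cR^{m-1}$ for large $R$, contrary to \eqref{eq:morrey}.

Two cases remain. In case (a), $m\ge4$ and $\xi''=0$, and we put $(r,z)=(\sigma,\rho)$ and $\alpha=m-3$. In case (b), $\xi'=0$, and we put $(r,z)=(\rho,\sigma)$ and $\alpha=1$. If $m=3$, we first reflect so that $\xi_3=1$. In both cases $W=c_mw(r)h(z)$, where
\[
 w=r^\alpha e^{-r^2/4},\qquad \frac{h'}h=-\frac z2+O(z^{-1}).
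\]
Define
\[
 A(z)=\int_0^\infty(|v_r|^2+q)w\,dr,\qquad B(z)=\int_0^\infty|v_z|^2w\,dr .
\]
For large $z$, \eqref{eq:morrey} gives $\int_z^{z+1}(A+B)\le C\Phi(z\xi,1)\le C_2$, where $C_2$ depends only on $m$. By \eqref{eq:linear}, the fields in \eqref{eq:reduced-stress} may grow polynomially in $r$. Fields of the form $g(z)\partial_z$ give
\[
 (A-B)'\le2\frac{h'}hB\le-\frac z2B
\]
for large $z$. Here the last term of \eqref{eq:reduced-stress} is absent in case (b) and has the favorable sign in case (a). Consequently
\begin{equation}\label{eq:slices}
 |A-B|\le C_2\quad\text{for large }z,\qquad \int_1^\infty zB\,dz<\infty .
\end{equation}
This expresses the asymptotic invariance in the direction $\xi$.

Choose $z_i\to\infty$ with $\int_{|z-z_i|\le K+1}z^2B\to0$. Let $\eta_i=\eta(z-z_i)$, where $\eta$ is a cutoff on $(-K-1,K+1)$ equal to $1$ on $[-K,K]$. To contradict \eqref{eq:lower}, it suffices to show that
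\begin{equation}\label{eq:goal}
 \iint\eta_i^2ew\,dr\,dz\to0 .
\end{equation}
We use $Y=f(r)\eta_i^2h^{-1}\partial_r$ in \eqref{eq:reduced-stress}, noting that $h|(\eta_i^2/h)'|\le Cz\eta_i$.

In case (a), take $f=\sqrt{2\alpha}-r$. Then $fw'/w\ge f^2/2$, and we obtain
\[
 \iint\eta_i^2\Bigl(1+\frac{f^2}2\Bigr)ew\le\iint\eta_i^2(|v_z|^2+q)w+C\iint z\eta_i|f||v_z||v_r|w .
\]
Since $q\le k^2/z^2$, Young's inequality gives \eqref{eq:goal}.

In case (b), take $f=-r$. We obtain
\[
 \frac12\iint\eta_i^2r^2ew\le\iint\eta_i^2|v_z|^2w+C\iint z\eta_ir|v_z||v_r|w,
\]
and so
\begin{equation}\label{eq:concentrate}
 \iint\eta_i^2r^2ew\to0 .
\end{equation}
We must still exclude concentration at $r=0$, which would correspond to a $k$-equivariant harmonic two-sphere. On the axis, $v$ is identically $\np$ or $-\np$, and after a reflection of the target we may assume it is $\np$. We show that
\begin{equation}\label{eq:cap}
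 v_3\ge\tfrac12\qquad\text{for }r\le1\text{ and all large }z .
\end{equation}
Suppose that $v_3(\bar r,\bar z)<\frac12$ with $\bar r\le1$ and $\bar z$ large. By \eqref{eq:linear}, $v_3(\bar r,z)\le\frac34$ for $\bar z\le z\le\bar z+c_v/\bar z$. For these $z$, the inequality $|\partial_rv_3|\le|v'||v_r|$ yields
\[
 A(z)\ge2ke^{-1/4}\int_0^{\bar r}|v'||v_r|\,dr\ge\frac k3 .
\]
If $k_0\ge3(C_2+1)$, then $B\ge1$ on this interval, which thus contributes at least $c_v$ to $\int zB$. By \eqref{eq:slices}, this cannot happen for arbitrarily large $\bar z$. This proves \eqref{eq:cap}.

Let $\chi(r)$ be a cutoff on $[0,1)$ equal to $1$ on $[0,\frac12]$. Testing $\Div(W\nabla v_3)=-2ev_3W$ with $\chi\eta_i^2/h$ and using \eqref{eq:cap}, we get
\[
 \iint\chi\eta_i^2ew\le\iint\bigl(|\chi'|\eta_i^2|v_r|+Cz\eta_i|v_z|\bigr)w .
\]
The right side tends to zero by \eqref{eq:concentrate} and the choice of $z_i$. Together with \eqref{eq:concentrate}, this proves \eqref{eq:goal} and hence \eqref{eq:terminal}.

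\vspace{2ex}
\noindent\textbf{Step 4. Gradient decay.}

Let $u(x,t)=v(x/\sqrt{-t})$. Estimate \eqref{eq:conical} is equivalent to a bound for $|du|$ on $\Sph^{m-1}\times[-1,0)$. If there is no such bound, parabolic point selection gives $x_j\to\xi\ne0$ and $t_j\uparrow0$ such that
\[
 s_j:=|du(x_j,t_j)|^{-1}\to0,\qquad |du|\le2/s_j\quad\text{on }B_{s_j}(x_j)\times[t_j-s_j^2,t_j].
\]
By interior estimates, $|du|\ge1/(2s_j)$ on $B_{cs_j}(x_j)\times[t_j-c^2s_j^2,t_j]$. For $t<t_j$ and $R=(-t)^{-1/2}$,
\[
 \frac{t_j-t}2\int|du(x,t)|^2G_{\sqrt{t_j-t}}(x-x_j)\,dx=\Phi\Bigl(Rx_j,\sqrt{1+R^2t_j}\Bigr).
\]
At $t=t_j-c^2s_j^2$ this quantity is at least a constant $c'>0$ independent of $j$. By Proposition~\ref{prop:mono}, the same holds at all earlier times. Letting $j\to\infty$ gives $\Phi(R\xi,1)\ge c'$ for every $R$, contrary to \eqref{eq:terminal}. Hence $v$ is conical.
\end{proof}

We can now describe the singularity of the flow.

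\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $v$ be given by Lemma~\ref{lem:main} and let $u(x,t)=v(x/\sqrt{-t})$. The integral in the statement equals $E(v)\in(0,\Lambda_m)$. By \eqref{eq:conical}, $|du|\le C/(|x|+\sqrt{-t})$. Interior estimates bound all derivatives of $u$ away from $(0,0)$, so $u$ extends smoothly as asserted. By self-similarity, $u(\cdot,0)$ is homogeneous of degree zero.

Suppose that $u(\cdot,0)$ is a constant $y_0$. On $\{|x|>1\}\times[-1,0]$, the bounded function $f=u-y_0$ satisfies $|\partial_tf-\Delta f|\le C|df|$ and vanishes at $t=0$. The backward uniqueness theorem in exterior domains \cite{ESS} states that such a function vanishes identically. Then $v$ is constant outside $B_1$. Smooth solutions of \eqref{eq:qhs} are real analytic, so $v$ is constant, a contradiction.
\end{proof}

It remains to check that different twisting numbers give infinitely many different maps.

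\begin{proof}[Proof of Theorem~\ref{thm:qhs}]
Compose the maps $v_k$ of Lemma~\ref{lem:main} with the equatorial embedding $\Sph^2\subset\Sph^n$. They remain conical quasi-harmonic spheres. Suppose that infinitely many of them lie in one orbit of the compact group $O(m)\times O(n+1)$. Then a subsequence with $k\to\infty$ has uniformly bounded gradient and converges to a map in the same orbit, which is nonconstant. But $k|v_k'|\le\rho|dv_k|$, so the limit takes values in $\{\pm\np\}$ and is constant. Hence the $v_k$ meet infinitely many orbits.
\end{proof}

\end{document}
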